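\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\lm}{\lambda}
\newcommand{\blm}{{\boldsymbol\lambda}}
\newcommand{\al}{\alpha}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ba}{\mathbf a}
\newcommand{\sF}{\mathsf F}
\newcommand{\sg}{\mathsf g}
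\newcommand{\sn}{\mathsf n}
\newcommand{\ot}{\otimes}
\newcommand{\Proof}{\noindent{\sl Proof.} }

\begin{document}

\title[Half Potentials and Theta Bases]
{Half Potentials on Convolution Varieties and Theta Bases of Tensor Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any simple complex algebraic group, we attach a valuation to each
Mirkovi\'c--Vilonen cycle in a convolution variety and show, by means of the
upper and lower half potentials, that it is monomial in the coordinates of a
cellular crystal. From this we deduce that the Goncharov--Shen basis of a
tensor product of any number of irreducible representations consists of theta
functions of Gross--Hacking--Keel--Kontsevich. In particular, the Satake basis
of tensor invariants is the theta basis of the configuration space of
decorated flags. As an application, the Satake basis contains the cluster
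monomials and is positive in every cluster chart.
\end{abstract}

\maketitle

\section{Introduction}

The geometric Satake correspondence (\cite{MV}) realizes the representations
of a simple algebraic group $G^\vee$ in the affine Grassmannian of its
Langlands dual $G$, and thereby equips them with bases of algebraic cycles.
For instance, the top-dimensional components of a fibre of the convolution map
form a basis of
\begin{equation}\label{inv}
(V(\lm_1)\ot\cdots\ot V(\lm_n))^{G^\vee},
\end{equation}
called the {\it Satake basis}. Goncharov and Shen (\cite{GS1}) extended it to
a basis of the whole tensor product, the {\it MV basis}, and parametrized both
by the tropical points at which a potential is non-negative.

The sum of the spaces \eqref{inv} is the coordinate ring of the configuration
space of $n$ decorated flags. For this ring the duality conjectures of Fock
and Goncharov (\cite{FG}), which form the background of \cite{GS1}, predict a
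basis indexed by tropical points whose members are positive Laurent
polynomials in every cluster chart. A basis of that kind is supplied by the
theta functions of Gross, Hacking, Keel and Kontsevich (\cite{GHKK}, see
\cite{GS2}). Thus there are two canonical bases, one defined by perverse
sheaves and one by broken lines, and the problem is whether they agree.

For a single representation, or equivalently for the coordinate ring of a
maximal unipotent subgroup, the corresponding question was raised in
\cite[1.5]{BKK}, \cite[Question 7.1]{Q2} and \cite[Sect.6]{Kam}. Our concern is
with arbitrarily many factors. There the MV basis is not the tensor product of
the bases of the factors: Baumann, Gaussent and Littelmann (\cite{BGL})
expressed the difference by intersection multiplicities, and it depends on the
highest weights. They also found certain cluster monomials in the MV basis of
one factor. In type ${\rm A}_1$ the MV basis of a tensor product is the dual
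canonical basis (\cite{BD}), but in general the Satake basis differs from the
latter (\cite{FKK}).

Our tool comes from the work of Kanakubo and Nakashima (\cite{KN}). They split
the Berenstein--Kazhdan potential (\cite{BK}) as
$\Phi^{(+)}+\Phi^{(-)}$, proved that the half $\Phi^{(+)}$ cuts out $B(\infty)$
in the cellular crystal $\Z^{l(w_0)}$, and covered the cellular crystal by
translates of $B(\infty)$ along a lattice commuting with the crystal
operators.

In this paper, we first show that the product of two MV basis vectors of
$m$-fold tensor products is computed by a fusion of cycles. Each cycle $Z_p$
is labelled by a point $p$ of a product of $m$ cellular crystals, together
with $m$ highest weights. We read the two half potentials as the conditions
for a monomial valuation on the Borel subgroup to be right and left invariant.
This allows us to glue the $m$ factors, and to prove that the valuation defined
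by $Z_p$ is monomial.

Next, we follow the zeros of minors along a degenerating loop, and find that a
structure constant vanishes unless certain piecewise linear paths exist.
Translations as in \cite{KN} extend the MV basis to a family indexed by the
whole lattice, and on the whole lattice this vanishing characterizes the theta
functions.

Finally, we obtain, for all $G$ and all $m$, the equality
\[
\sF(\lan Z_p\ran)=\vartheta_p,
\]
where $\sF$ is the expansion in Lusztig coordinates (Theorem \ref{main}).
Consequently the Satake basis of \eqref{inv} is the theta basis for every
$n\geq3$ (Theorem \ref{satake}). The proof is uniform in $m$ and does not take
the case of one factor as an input. We do not treat surfaces other than the
disc.

Several ingredients are borrowed. The parametrization of MV cycles by string
data is due to Baumann and Gaussent (\cite{BG}), and the use of potentials to
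obtain invariance of cycles goes back to \cite{GS1}. Tropicalizing
non-archimedean discs in order to reach theta functions is the method of Keel
and Yu (\cite{KY}). The language of pointed elements is that of Qin
(\cite{Q1}).

The paper is arranged in the following way. Sect.2 fixes notation. In Sect.3
we recall MV bases and prove the product formula. In Sect.4 we recall theta
functions and characterize them by a condition ${\bf T}$. Sect.5 computes the
valuations of MV cycles, Sect.6 constructs the piecewise linear paths, and
Sect.7 deals with translations. The main theorems are in the last section.

\section{Preliminaries and Settings}

Let $G$ be a simple complex algebraic group of adjoint type, with maximal
torus $T$, opposite Borel subgroups $B,B^-$ and unipotent radicals $U,U^-$.
Let $\al_i$ and $h_i$ $(i\in I)$ be the simple roots and coroots,
$\ba_{ij}=\lan\al_j,h_i\ran$, $\rho$ the half sum of the positive roots, $w_0$
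the longest Weyl group element and $N=l(w_0)$. We write $x_i(t)\in U$ and
$y_i(t)\in U^-$ for the simple root subgroups, and put
$\overline s_i=x_i(-1)y_i(1)x_i(-1)$. The fundamental weights $\Lambda_i$ and
the generalized minors $\Delta_{\gamma,\gamma'}$ (\cite{FZ}) are those of the
simply connected cover, in which we evaluate products of the $x_i(t)$ and
$y_i(t)$. We put $\N=\Z_{\geq0}$.

The lattice $P=X_*(T)$ is the weight lattice of the simply connected group
$G^\vee$, whose simple roots are the $h_i$. Let $P_+$ be the set of dominant
weights and $\lm^*=-w_0\lm$. Let $E_i$ be the simple root vectors of $G^\vee$,
normalized as in \cite{BKK}, and $U^\vee$ the corresponding unipotent group.
The irreducible $G^\vee$-module $V(\lm)$ has a highest weight vector $u_\lm$,
and $u^*_\lm$ denotes the coefficient of $u_\lm$ in the weight decomposition.
For $\blm=(\lm_1,\dots,\lm_m)\in P_+^m$ set $|\blm|=\sum_a\lm_a$ and
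\[
V(\blm)=V(\lm_1)\ot\cdots\ot V(\lm_m),\qquad
\cR_m=\bigoplus_{\blm\in P^m_+}V(\blm).
\]
The Cartan product in each factor, with $u_\lm u_{\lm'}=u_{\lm+\lm'}$, makes
$\cR_m$ the ring of functions of $m$ decorated flags.

Fix a word ${\bf i}=i_1\cdots i_\ell$, $\ell=mN$, which is a concatenation of
$m$ reduced words for $w_0$, called {\it blocks}. Let $a(k)$ be the number of
the block containing the position $k$. Let $k^+$ (resp.\ $k^-$) be the next
(resp.\ previous) position carrying the letter $i_k$, or $\infty$ (resp.\ $0$)
if there is none. Put
\[
M=P^m\oplus\Z^\ell\ni p=(\blm;p_1,\dots,p_\ell),\qquad
\xi^p=\xi^{\blm}\xi_1^{p_1}\cdots\xi_\ell^{p_\ell}\in\C[M].
\]
With $\sn_a=\prod_{k=(a-1)N+1}^{\ell}\exp(\xi_kE_{i_k})$, the factors being in
increasing order, define
\begin{equation}\label{F}
\sF(v)=\xi^{\blm}\,(u^*_{\lm_1}\sn_1\ot\cdots\ot u^*_{\lm_m}\sn_m)(v)
\qquad(v\in V(\blm)).
\end{equation}
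Since the tuples $(\sn_1,\dots,\sn_m)$ are dense in $(U^\vee)^m$, the map
$\sF:\cR_m\to\C[M]$ is an injective algebra homomorphism.

\section{Mirkovi\'c--Vilonen bases of tensor products}

\subsection{MV cycles}
Let $\cO=\C[[z]]$, $\cK=\C((z))$ and $\Gr=G(\cK)/G(\cO)$, with base point
$L_0$. We write $[g]$ for the class of $g$, and $T_\mu=U^-(\cK)[z^\mu]$. Let
$X(\blm,\mu)$ be the variety of those $(L_1,\dots,L_m)\in\Gr^m$ such that
$L_m\in T_\mu$ and the relative position of $(L_{a-1},L_a)$ is at most $\lm_a$
for each $a$. Its irreducible components are the {\it MV cycles} of type
$\blm$ and weight $\mu$. They are stable under $B^-(\cO)$.

\begin{thm}[\cite{GS1}, {\cite[Sect.2--5]{BGL}}]\label{BGL}
\begin{enumerate}
\item The MV cycles $Z$ of type $\blm$ and weight $\mu$ have dimension
$\lan\rho,|\blm|-\mu\ran$, and their classes $\lan Z\ran$ form a basis of
$V(\blm)_\mu$.
\item For MV cycles $Z_a$ of type $\lm_a$, the set
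\[
\{([b_1],[b_1b_2],\dots,[b_1\cdots b_m])\mid b_a\in B^-(\cK),\ [b_a]\in Z_a\}
\]
is an iterated fibration, dense in an MV cycle
$Z_1\ltimes\cdots\ltimes Z_m$. Every MV cycle of type $\blm$ arises exactly
once in this way.
\item The kernel of any power of $E_i$ is spanned by a part of the basis. So
is $V(\blm)^{G^\vee}$, and this part is the Satake basis.
\item Let the $a$-th modification take place at a point $z_a\in\C$. The
vector $\lan Z_1\ran\ot\cdots\ot\lan Z_m\ran$ is represented by the
specialization to $z_1=\cdots=z_m=0$ of the cycle
$Z_1\times\cdots\times Z_m$ given over distinct points. In it,
$Z_1\ltimes\cdots\ltimes Z_m$ has multiplicity one.
\end{enumerate}
\end{thm}

\subsection{Fusion of MV cycles}
Let $\mathcal Gr\to\C$ be the Beilinson--Drinfeld Grassmannian whose fibre over
$s$ is $G(\C[z,z^{-1},(z-s)^{-1}])/G(\C[z])$. This fibre is $\Gr\times\Gr$ for
$s\ne0$ and $\Gr$ for $s=0$. For MV cycles $Z,Z'$ of types $\blm,\blm'$ and
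weights $\mu,\mu'$, let $\mathcal Y(Z,Z')$ be the closure of
$Z\times Z'\times\C^\times$ in the $m$-th fibre power of $\mathcal Gr$. Let
$Z*Z'$ be the sum of the MV cycles of type $\blm+\blm'$ and weight $\mu+\mu'$,
each taken with its multiplicity in the fibre of $\mathcal Y(Z,Z')$ over $0$.

\begin{thm}[\cite{BKK}]\label{BKK}
Let $m=1$.
\begin{enumerate}
\item The functions $f_Z(g)=u^*_\lm(g\lan Z\ran)$, for all $\lm$ and all $Z$ of
type $\lm$, constitute a biperfect basis of $\C[U^\vee]$. In particular, for a
member $f$ of this basis, the leading coefficient of $f(\exp(\xi E_i)\,\cdot\,)$
as a polynomial in $\xi$ is the member $(\tilde e_i^*)^{\max}f$.
\item One has $\lan Z\ran\lan Z'\ran=\lan Z*Z'\ran$.
\end{enumerate}
\end{thm}

\begin{pro}\label{fusion}
For any $m$, one has $\lan Z\ran\lan Z'\ran=\lan Z*Z'\ran$ in $\cR_m$.
\end{pro}
\Proof
Over a point $(z_1,\dots,z_m,s)\in\C^{m+1}$, consider the chains of $m$
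successive modifications of the trivial $G$-bundle on $\mathbb P^1$, the $a$-th
one being bounded by $\lm_a$ at $z_a$ and by $\lm'_a$ at $z_a+s$ (by
$\lm_a+\lm'_a$ if $s=0$). At each point of the line the composite modification
lies in some $T_\kappa$. We impose the locally closed condition that these
$\kappa$ add up to $\mu+\mu'$, and obtain a family $\mathcal X\to\C^{m+1}$. By
factorization, each fibre is a finite union of products of varieties
$X(\cdot,\cdot)$. By Theorem \ref{BGL}(i) its dimension is at most
$d=\lan\rho,|\blm|+|\blm'|-\mu-\mu'\ran$.

Take MV cycles $Z_a,Z'_a$ of types $\lm_a,\lm'_a$, with total weights
$\mu,\mu'$. Let $\mathcal Z\subset\mathcal X$ be the closure of the constant
family $\prod_a(Z_a\times Z'_a)$ over the locus where all $2m$ points differ.
For a linear subspace $S\subset\C^{m+1}$, the bound on fibres shows that the
Gysin restriction $\mathcal Z|_S$ is a well-defined cycle of dimension
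$d+\dim S$, all of whose components dominate $S$. Hence it can be computed over
any dense open subset of $S$. Gysin restrictions are transitive and compatible
with products (\cite[Chap.6]{Ful}). We compute $\mathcal Z|_{\{0\}}$ in two
ways.

Let $S=\{s=0\}$. Near a general point of $S$ the family is a product of $m$
families as in Theorem \ref{BKK}(ii), so $\mathcal Z|_S$ is the closure of
$\prod_a(Z_a*Z'_a)$. By Theorem \ref{BGL}(iv), $\mathcal Z|_{\{0\}}$ represents
$vv'$, where $v=\bigotimes_a\lan Z_a\ran$ and $v'=\bigotimes_a\lan Z'_a\ran$.

Let $S=\{z_1=\cdots=z_m=0\}$. Near a point of $S$ with $s\neq0$ the family is a
product of two families as in Theorem \ref{BGL}(iv). So $\mathcal Z|_S$ is the
closure of $C\times C'\times\C^\times$, where the cycles $C,C'$ represent
$v,v'$, and $\mathcal Z|_{\{0\}}=C*C'$.

Thus $\lan C\ran\lan C'\ran=\lan C*C'\ran$. The vectors $v$ and $v'$ span the
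weight spaces, and both sides are bilinear. \qed

\section{Theta functions on cellular crystals}

\subsection{The seed}
Let $e_k$ be the standard basis of $\Z^\ell\subset M$, $e_\infty=0$ and
$J=\{k\mid k^+\ne\infty\}$. Define
\[
v_k=e_{k^+}-e_k,\qquad
\tau_k(p)=p_k+\sum_{l<k}\ba_{i_l,i_k}p_l
-\lan\al_{i_k},\lm_1+\cdots+\lm_{a(k)}\ran\qquad(1\leq k\leq\ell),
\]
and $\delta_k=\tau_k-\tau_{k^+}$, $Y_k=\xi^{v_k}=\xi_{k^+}/\xi_k$ for $k\in J$.
Then
\begin{gather}
\tau_j(v_k)=\begin{cases}-1&j=k\text{ or }j=k^+,\\
-\ba_{i_k,i_j}&k<j<k^+,\\0&\text{otherwise},\end{cases}\label{tauv}\\
\delta_k(p)=o_k-p_k-\sum_{k<l<k^+}\ba_{i_l,i_k}p_l-p_{k^+},\label{delta}
\end{gather}
where $o_k=\lan\al_{i_k},\lm_{a(k^+)}\ran$ if $a(k^+)>a(k)$, and $o_k=0$
otherwise. For $m=1$ the $-\delta_k$ are the functions $\beta_k$ of \cite{KN}
for $G^\vee$.

By \eqref{tauv}, $\delta_j(v_k)$ is $1$ if $j^+=k$, is $-1$ if $j=k^+$, is
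$\ba_{i_k,i_j}$ if $j<k<j^+<k^+$, is $-\ba_{i_k,i_j}$ if $k<j<k^+<j^+$, and is
$0$ otherwise. This is the usual exchange matrix of the word ${\bf i}$ for
$G^\vee$ (\cite{BFZ,SW}), and it fixes our convention for the overall sign. The
$v_k$ $(k\in J)$ are part of a basis of $M$, and the $\delta_k$ are part of a
basis of the dual lattice. Completing the latter and dualizing, we get a seed
of full rank in $\C[M]$. Its theta functions do not depend on the completion.

Choose $d_k>0$ such that $(d_j\delta_j(v_k))_{j,k\in J}$ is skew-symmetric. For
$n\in\N^J$ and $x\in M_\R$ put $v(n)=\sum n_kv_k$, $Y^n=\xi^{v(n)}$ and
$(n,x)=\sum d_kn_k\delta_k(x)$, so that
\begin{equation}\label{skew}
(n,v(n'))=-(n',v(n)).
\end{equation}
Let $n^\perp=\{x\mid(n,x)=0\}$. We order $\N^J$ componentwise, and call $n$
{\it simple} if it is a multiple of a unit vector ${\bf 1}_k$. A point is
{\it $n$-regular} if it lies on no hyperplane $n'^\perp$ with $0<n'\leq n$. Let
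$\mathfrak m$ be the maximal ideal of $\C[[Y_k\mid k\in J]]$.

\subsection{Theta functions}
We recall the construction of \cite[Sect.1 and 3]{GHKK}. A {\it wall} is a
closed polyhedral cone of full dimension in some $n_0^\perp$, with
$n_0\in\N^J$ primitive, together with a power series in $Y^{n_0}$ with constant
term $1$. It is {\it outgoing} if it does not contain $v(n_0)$. Up to
equivalence there is a unique consistent scattering diagram $\mathfrak D$ made
of the walls $(\ker\delta_k,1+Y_k)$ and of outgoing walls. Modulo any power of
$\mathfrak m$ it has finitely many nontrivial walls.

A {\it broken line} for $p\in M$ comes from infinity carrying the monomial
$\xi^p$, and always travels with velocity opposite to its exponent. On a wall
it may replace its monomial by a term of the product of that monomial with a
prescribed power of the wall function. For a general point $Q$, let
$\vartheta_{Q,p}\in\xi^p(1+\mathfrak m)$ be the sum of the final monomials of
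the broken lines ending at $Q$. Put $\vartheta_p=\vartheta_{Q,p}$ when
$\delta_k(Q)>0$ for all $k$.

\begin{thm}[{\cite[Sect.1, 3, 4 and 7]{GHKK}}]\label{GHKK}
\begin{enumerate}
\item For general $Q$ there is a continuous algebra automorphism sending
$\vartheta_p$ to $\vartheta_{Q,p}$ for all $p$.
\item If $\delta_k(p)\geq0$ for all $k\in J$, then $\vartheta_p=\xi^p$.
\item Cluster monomials are theta functions. If $\vartheta_p$ is a Laurent
polynomial, then in every cluster it is a Laurent polynomial with non-negative
integer coefficients.
\end{enumerate}
\end{thm}

By the uniqueness of $\mathfrak D$, setting $Y_k=0$ for all $k$ outside a subset
$J'\subset J$ yields the scattering diagram, and hence the theta functions, of
the seed with mutable set $J'$. For $J'=\{k\}$ we get
\begin{equation}\label{theta1}
(\xi^{-p}\vartheta_p)|_{Y_j=0\ (j\ne k)}=(1+Y_k)^{\max(0,-\delta_k(p))}.
\end{equation}

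\subsection{Condition ${\bf T}$}
A {\it pointed family} is a family $(S_p)_{p\in M}$ with
$S_p\in\xi^p(1+\mathfrak m)$. Its structure constants are defined by the formal
expansion
\[
S_pS_q=\sum_{n\in\N^J}c(p,q;n)\,S_{p+q+v(n)}.
\]
A {\it wall system} is a collection of closed cones $W(n)\subset n^\perp$
$(0\neq n\in\N^J)$, not necessarily convex, such that for non-simple $n$ the
set $W(n)$ is nowhere dense in $n^\perp$ near $v(n)$. A {\it path} from $Q$ in
the direction $p$ is a map
\[
\gamma(\sigma)=Q+\sigma p+\sum_j\min(\sigma,\sigma_j)\,v(n^{(j)})
\qquad(\sigma\geq0),
\]
given with finitely many $\sigma_j>0$ and $0\ne n^{(j)}\in\N^J$ such that
$\gamma(\sigma_j)\in W(n^{(j)})$. Its {\it class} is $\sum_jn^{(j)}$.

\begin{df}[The condition ${\bf T}$]
A pointed family satisfies the condition ${\bf T}$ if there is a wall system
with the following property. Whenever $c(p,q;n)\ne0$ and $r=p+q+v(n)$ is
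$n$-regular, every neighbourhood of $r$ contains a point from which there are
paths in the directions $p$ and $q$ whose classes add up to $n$.
\end{df}

\begin{lem}\label{thetaT}
The family $(\vartheta_p)$ satisfies the condition ${\bf T}$.
\end{lem}
\Proof
Let $W(n)$ be the union of the finitely many walls in $n^\perp$ which are
nontrivial modulo $\mathfrak m^{1+\sum n_k}$. For non-simple $n$ they are
outgoing, so this is a wall system. A broken line, run backwards, is a path.

Let $r$ be $n$-regular, and let $Q$ be a general point in the same chamber as
$r$ of the arrangement $\{n'^\perp\}_{0<n'\leq n}$. The ray $Q+\R_{\geq0}r$
stays in this chamber. Hence a broken line of class at most $n$ which ends at
$Q$ with exponent $r$ does not bend. So the coefficient of $\xi^r$ in
$\vartheta_{Q,p+q+v(n')}$ is $1$ for $n'=n$ and $0$ otherwise. By Theorem
\ref{GHKK}(i), $c(p,q;n)$ is the coefficient of $\xi^r$ in
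$\vartheta_{Q,p}\vartheta_{Q,q}$. If it is nonzero, the two paths exist. \qed

\begin{thm}\label{unique}
Let $(S_p)$ be a pointed family satisfying the condition ${\bf T}$ and the
formula \eqref{theta1}. If $S_p=\vartheta_p$ for all $p$ in a generating set of
$M$, then $S_p=\vartheta_p$ for all $p$.
\end{thm}
\Proof
Suppose not. Take $n$ minimal such that the coefficient $D(p)$ of $Y^n$ in
$\xi^{-p}(S_p-\vartheta_p)$ is not identically zero. By \eqref{theta1}, $n$ is
not simple. The structure constants of the two families agree in classes
$n'<n$. Comparing the coefficients of $\xi^{p+q}Y^n$ in the products, we see
that in the class $n$ they differ by $D(p)+D(q)-D(p+q)$. We use the union of
the two wall systems, which is a wall system. Thus $D(p+q)=D(p)+D(q)$ whenever
$p+q+v(n)$ is $n$-regular and the paths required by ${\bf T}$ do not exist. We
shall deduce that $D$ is additive on $M$. Since $D$ vanishes on a generating
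set, this is a contradiction.

Call $q\in M$ {\it deep} in an open convex cone $\Omega$ if
$q+v(n')\in\Omega$ for $0\leq n'\leq n$. The deep elements form a semigroup
which generates the group $M$. A path of class at most $n$ which starts in
$\Omega$ in a deep direction stays in $\Omega$.

(a) Let $\Sigma$ be an open chamber of $\{n'^\perp\}_{0<n'\leq n}$, let $q$ be
deep in $\Sigma$ and $p+v(n)\in\overline\Sigma$. Then $p+q+v(n)\in\Sigma$.
Suppose that there are two paths as in ${\bf T}$ from $Q\in\Sigma$. The one in
the direction $q$ stays in $\Sigma$, so its class is $0$. The other has class
$n$, so its first bend lies on $Q+\R_{\geq0}(p+v(n))\subset\Sigma$, which is
impossible. Hence $D(p+q)=D(p)+D(q)$.

In particular $D$ is additive on the deep elements, and agrees there with a
homomorphism $D_\Sigma:M\to\C$. Choosing $q$ with both $q$ and $p+q$ deep, we
get $D(p)=D_\Sigma(p)$ whenever $p+v(n)\in\overline\Sigma$. It remains to show
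that $D_\Sigma$ is independent of $\Sigma$.

(b) Let $\Omega$ be an open convex cone meeting two chambers $\Sigma,\Sigma'$.
Assume that $n$ is not a sum of classes $n'\leq n$ with
$W(n')\cap\Omega\neq\emptyset$. Take $p$ deep in $\Omega\cap\Sigma'$, and then
$q$ deep in $\Omega\cap\Sigma$ with $p+q+v(n)\in\Sigma$. Two paths as in
${\bf T}$, starting near $p+q+v(n)$, would stay in $\Omega$, so they do not
exist. Therefore $D_{\Sigma'}(p)=D_\Sigma(p+q)-D_\Sigma(q)=D_\Sigma(p)$, and
$D_{\Sigma'}=D_\Sigma$.

(c) Let $\Sigma,\Sigma'$ share a facet in a hyperplane $n_0^\perp\ne n^\perp$.
A small conical neighbourhood $\Omega$ of an interior point of the facet meets
$W(n')$, $n'\leq n$, only for $n'$ proportional to $n_0$, so (b) applies. Hence
$D_\Sigma$ is constant on each side of $n^\perp$. As $n$ is not simple, there is
a point of $n^\perp$ near $v(n)$ which lies in no $W(n')$ with $n'\leq n$.
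Applying (b) to a small conical neighbourhood of this point, we find that the
two sides agree. \qed

\section{Half potentials and valuations of MV cycles}

\subsection{Labels of MV cycles}
For a reduced longest word ${\bf j}=j_1\cdots j_N$, we use the chart of $B^-$
from \cite{BK,KN}:
\[
\Theta_{\bf j}(\eta,c)=\eta\,{\bf y}_{j_1}(c_1)\cdots{\bf y}_{j_N}(c_N),
\qquad{\bf y}_i(c)=y_i(c)c^{-h_i},\quad\eta\in T.
\]
Moving the torus factors to the right gives
$y_{j_1}(t_1)\cdots y_{j_N}(t_N)\eta'$, where $(t,\eta')$ is obtained from
$(\eta,c)$ by an invertible monomial change. The half potentials are
$\Phi^{(\pm)}=\sum_i\Phi^{(\pm)}_i$, where the rational functions
$\Phi^{(\pm)}_i$ on $B^-$ are given in suitable charts by
\begin{equation}\label{half}
\Phi^{(+)}_{j_N}=c_N=\frac1{t_N\,\al_{j_N}(\eta')},\qquad
\Phi^{(-)}_{j_1}=\frac{\al_{j_1}(\eta)}{c_1}=\frac1{t_1}.
\end{equation}
A tilde denotes tropicalization, with $+$ replaced by $\min$.

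Let $Z$ be an MV cycle of type $\lm\in P_+$. Its {\it ${\bf j}$-string} is the
lexicographically largest exponent $(p_1,\dots,p_N)$ in
$f_Z(\exp(\xi_1E_{j_1})\cdots\exp(\xi_NE_{j_N}))$. By Theorem \ref{BKK}(i), it
is the image of $f_Z\in B(\infty)$ under the Kashiwara embedding into the
cellular crystal, and the corresponding coefficient is $1$.

\begin{thm}\label{string}
\begin{enumerate}
\item {\rm(\cite[Theorem 5.2]{BZ})} The transition maps between the charts
$\Theta_{\bf j}$ are subtraction-free, and their tropicalizations transform
the strings into each other.
\item {\rm(\cite[Theorems 5.11, 6.13]{KN}, \cite{BK})} The condition
$\widetilde\Phi^{(+)}\geq0$ cuts out $B(\infty)$ in $\Z^N$. A point
$(\lm;p_1,\dots,p_N)$ consists of the type and the string of an MV cycle if and
only if both $\widetilde\Phi^{(+)}$ and $\widetilde\Phi^{(-)}$ are non-negative
at it.
\item {\rm(\cite[Theorem 4.6]{BG})} The points $[\Theta_{\bf j}(z^\lm,c)]$ with
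$c_k\in\cK$ and $\ord c_k=p_k$ form a dense subset of this MV cycle.
\end{enumerate}
\end{thm}
In \cite{BG}, (iii) is written in the coordinates $t_k$, after translating the
lowest vertex of the cycle to $0$.

The {\it label} of $Z_1\ltimes\cdots\ltimes Z_m$ is the element $p\in M$ formed
by $\blm$ and the strings of the $Z_a$ with respect to the blocks of ${\bf i}$.
We denote this cycle by $Z_p$. Its weight is $|\blm|-\sum_kp_kh_{i_k}$.

\subsection{Valuations}
Let $\mathbb T=T^m\times(\C^\times)^\ell$, a torus with cocharacter lattice $M$.
The charts of the $m$ blocks identify $\mathbb T$ with an open set of tuples
$(b_1,\dots,b_m)\in(B^-)^m$. Define
\[
\Theta:\mathbb T\to G^m,\qquad
(b_1,\dots,b_m)\mapsto(b_1,b_1b_2,\dots,b_1\cdots b_m).
\]
For $p\in M_\R$ let $\nu_p$ be the monomial valuation on $\C(\mathbb T)$: its
value on a Laurent polynomial is the least pairing of $p$ with an exponent.

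\begin{lem}\label{invariant}
If $p$ is a label, then $\nu_p$ is invariant under the left and right
translations of each $b_a$ by $B^-$.
\end{lem}
\Proof
First, changing the word of a block, and transforming $p$ tropically, does not
change $\nu_p$. Indeed, by Theorem \ref{string}(i) the two valuations agree on
the new coordinates. If $p$ has $\mathbb Q$-linearly independent coordinates,
then so does its transform. Distinct monomials in the new coordinates then have
distinct values, so the valuations coincide. The general case follows by
continuity in $p$.

Translations by $T$ multiply the coordinates by constants. For the right
translation by $y_i(e)$, $e\in\C$, use a word ending with $i$. By \eqref{half},
only one of the coordinates $(t,\eta')$ changes, namely
\[
t_N\mapsto t_N+e\,\al_i(\eta')^{-1}=t_N(1+e\,\Phi^{(+)}_i).
\]
Since $\nu_p(\Phi^{(+)}_i)\geq0$, this substitution does not decrease the value
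of any polynomial in $t_N$ whose coefficients are Laurent polynomials in the
other coordinates. The same holds for its inverse, so $\nu_p$ is preserved. For
the left translation, use a word beginning with $i$. Then
$t_1\mapsto t_1(1+e\,\Phi^{(-)}_i)$, and $\nu_p(\Phi^{(-)}_i)\geq0$. These
elements generate $B^-$. \qed

For $L\in\Gr^m$ with a lift ${\bf g}\in G(\cK)^m$, and $0\ne f\in\C[G^m]$, set
\[
\nu_L(f)=\min_{{\bf c}\in G^m}\ord f({\bf g}{\bf c}).
\]
This is the least order at ${\bf g}$ of the functions in the finite-dimensional
module generated by $f$ under right translation. Hence it does not depend on
the lift, it is attained for general ${\bf c}$, and it is upper semicontinuous
in $L$. For an MV cycle $Z$ let $\nu_Z(f)=\min_{L\in Z}\nu_L(f)$, which is
attained on a dense open subset.

\begin{pro}\label{monomial}
If $f\in\C[G^m]$ is right $U^m$-invariant, then
$\nu_{Z_p}(f)=\nu_p(f\circ\Theta)$.
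\end{pro}
\Proof
Let $\mathbb T_p=z^p\,\mathbb T(\cO)$. By Theorem \ref{string}(iii), applied to
the successive fibres in Theorem \ref{BGL}(ii), the image of
$\Theta(\mathbb T_p)$ in $\Gr^m$ is a dense subset of $Z_p$. Since $B^-U$ is
dense in $G$, we get
\[
\nu_{Z_p}(f)=\min_{{\bf c}\in(B^-)^m}\ \min_{x\in\mathbb T_p}
\ord f(\Theta(x){\bf c})
=\min_{{\bf c}\in(B^-)^m}\nu_p\bigl(f(\Theta(\cdot){\bf c})\bigr).
\]
Multiplication by ${\bf c}$ replaces $b_a$ by
${\bf c}_{a-1}^{-1}b_a{\bf c}_a$, where ${\bf c}_0=1$. Now apply Lemma
\ref{invariant}. \qed

We shall write $\nu_p(f)$ for $\nu_p(f\circ\Theta)$.

\subsection{Chamber minors}
Let $\Delta({\bf g})=\prod_a\Delta_{-2\rho,2\rho}(g_{a-1}^{-1}g_a)$ for
${\bf g}=(g_a)\in G^m$, with $g_0=1$. It is right $U^m$-invariant, and it is
nonzero exactly when consecutive flags $g_{a-1}B,g_aB$ are opposite. Since
$\Theta_{\bf j}(\eta,c)\in\eta\,U\overline w_0U$, we have
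\begin{equation}\label{side}
\nu_p(\Delta)=-\lan2\rho,|\blm|\ran.
\end{equation}
For $\chi\in\C^\ell$ put
\[
\sg_k=x_{i_1}(\chi_1)\overline s_{i_1}\cdots x_{i_k}(\chi_k)\overline s_{i_k},
\qquad A_k=\Delta_{\Lambda_{i_k},\Lambda_{i_k}}(\sg_k),\qquad A_0=1.
\]
If $\Delta({\bf g})\ne0$, there is a unique $\chi$ with $g_aB=\sg_{aN}B$ for all
$a$. This makes $\{\Delta\ne0\}$ a $B^m$-bundle over $\C^\ell$, along which we
pull back functions.

Write $b_1\cdots b_m\in y_{i_1}(t_1)\cdots y_{i_\ell}(t_\ell)T$ by moving all
torus factors to the right. Then $t_k$ is the character $\tau_k$ of
$\mathbb T$. A chain of flags of a given reduced type is determined by its ends,
so $\sg_kB=y_{i_1}(t_1)\cdots y_{i_k}(t_k)B$ for all $k$. Thus the $t_k$ are
birational coordinates on $\C^\ell$. The following is a form of the Chamber
Ansatz (cf.\ \cite{FZ,SW}); we include a proof.

\begin{lem}\label{chamber}
\begin{enumerate}
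\item $t_k=\prod_{l=1}^\ell A_l^{\tau_k(v_l)}$.
\item $A_1,\dots,A_\ell$ are pairwise non-proportional irreducible polynomials.
\item For $k\in J$, the function
$A'_k=(1+t_k/t_{k^+})A_k^{-1}\prod_lA_l^{\max(0,-\delta_k(v_l))}$ is a
polynomial on $\C^\ell$.
\end{enumerate}
\end{lem}
\Proof
Let $i=i_k$. Note that $\Delta_{\Lambda_j,\Lambda_j}(\sg_k)=A_l$, where $l$ is
the last position $\leq k$ with $i_l=j$, or $l=0$ if there is none.

(i) Write $\sg_k=y_{i_1}(t_1)\cdots y_{i_k}(t_k)\mathsf b_k$ with $\mathsf b_k$
in the Borel subgroup. Then
$\mathsf b_{k-1}x_i(\chi_k)\overline s_i=y_i(t_k)\mathsf b_k$. Apply both sides
to a highest weight vector of weight $\Lambda_i$, and compare the components of
weight $s_i\Lambda_i=-\Lambda_i-\sum_{j\ne i}\ba_{ji}\Lambda_j$. We get
\[
t_kA_k=A_{k^-}^{-1}\prod_{j\ne i}
\Delta_{\Lambda_j,\Lambda_j}(\sg_{k-1})^{-\ba_{ji}},
\]
which is (i) by \eqref{tauv}.

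(ii) We have $A_k=\chi_kA_{k^-}+\Delta_{\Lambda_i,s_i\Lambda_i}(\sg_{k-1})$,
and the earlier $A_l$ do not involve $\chi_k$. By \cite[Theorem 1.17]{FZ},
\[
\Delta_{\Lambda_i,\Lambda_i}\Delta_{s_i\Lambda_i,s_i\Lambda_i}
-\Delta_{s_i\Lambda_i,\Lambda_i}\Delta_{\Lambda_i,s_i\Lambda_i}
=\prod_{j\ne i}\Delta_{\Lambda_j,\Lambda_j}^{-\ba_{ji}}.
\]
Evaluating at $\sg_{k-1}$, we see that a common prime factor of the two
coefficients of $A_k$ would divide both $A_{k^-}$ and another $A_l$ with $l<k$.
So (ii) follows by induction.

(iii) The sum of the $t_l$ with $l\leq j$ and $i_l=i$ equals
$\Delta_{s_i\Lambda_i,\Lambda_i}(\sg_j)/\Delta_{\Lambda_i,\Lambda_i}(\sg_j)$.
Taking $j=k^+$ and $j=k-1$ shows that $t_k+t_{k^+}$ has no pole along $A_k=0$,
whereas $t_{k^+}$ has one. So $1+t_k/t_{k^+}$ vanishes along $A_k=0$. By (i),
$t_k/t_{k^+}=\prod_lA_l^{\delta_k(v_l)}$ with $\delta_k(v_k)=0$, and (iii)
follows. \qed

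\section{Structure constants of the MV basis}

Define $W(n)=n^\perp$ for simple $n$, and otherwise
\begin{equation}\label{W}
W(n)=\bigcup_{n'}\bigl((n^\perp\cap n'^\perp)-\R_{\geq0}\,v(n)\bigr),
\end{equation}
where $0<n'\leq n$ runs over the classes not proportional to $n$. If
$(n',v(n))=0$, the corresponding cone has codimension two in $M_\R$. Otherwise
it does not contain $v(n)$. Hence this is a wall system.

\begin{pro}\label{trop}
Suppose that $\lan Z_r\ran$ occurs in $\lan Z_p\ran\lan Z_q\ran$.
\begin{enumerate}
\item One has $r=p+q+v(n)$ for some $n\in\N^J$.
\item If $n=j{\bf 1}_k$, then
$j\leq\min(0,\delta_k(p+q))-\min(0,\delta_k(p))-\min(0,\delta_k(q))$.
\item If $r$ is $n$-regular, then there are paths from $r$ in the directions $p$
and $q$ whose classes add up to $n$.
\end{enumerate}
\end{pro}
\Proof
{\it Step 1: a degenerating loop.}
Choose $e$ such that all $\Delta^eA_l$ and $\Delta^eA'_k$ are regular on $G^m$,
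and let $\mathcal E$ consist of these functions and $\Delta$. By Proposition
\ref{fusion}, $Z_r$ lies in the special fibre of the irreducible variety
$\mathcal Y(Z_p,Z_q)$. So there is a $\C[[\epsilon]]$-point of this variety whose
closed point lies in $Z_r$, and whose generic point lies in
$Z_p\times Z_q\times\C^\times$. We may choose both in the open sets where
$\nu_L(f)$ is minimal for all $f\in\mathcal E$. A $G$-bundle on $\mathbb P^1$
over $\C[[\epsilon]]$ is trivial on the affine line (\cite{DS}), so our point is
represented by
\[
0\ne s\in\epsilon\C[[\epsilon]],\qquad
{\bf g}(z)\in G\bigl(\C[[\epsilon]][z,z^{-1},(z-s)^{-1}]\bigr)^m.
\]
Let $K$ be the algebraic closure of $\C((\epsilon))$, with its valuation
normalized by $\val s=1$.

Replace ${\bf g}$ by ${\bf g}{\bf c}$ with general ${\bf c}\in G^m(\C)$. By
Proposition \ref{monomial}, for $f\in\mathcal E$ we then have
\begin{equation}\label{factor}
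f({\bf g}(z))=z^{\nu_p(f)}(z-s)^{\nu_q(f)}P_f(z),\qquad
P_f\in\C[[\epsilon]][z],\quad P_f(0)P_f(s)\ne0,
\end{equation}
and $P_f|_{\epsilon=0}$ vanishes at $z=0$ to the order
\[
n(f):=\nu_r(f)-\nu_p(f)-\nu_q(f).
\]
We may also assume that, for $j\ne k$ and $\zeta\in K\setminus\{0,s\}$, the
point ${\bf g}(\zeta)$ does not lie in $\{\Delta\ne0,\ A_j=A_k=0\}$. Indeed,
this locus has codimension at least two by Lemma \ref{chamber}(ii). So the
${\bf c}$ for which the curve ${\bf g}{\bf c}$ meets it lie in a proper closed
subset of $G^m_K$, while $G^m(\C)$ is dense in $G^m_K$.

Call $\zeta\in K$ {\it small} if $\val\zeta>0$. By Weierstrass preparation,
$P_f$ has exactly $n(f)$ small roots $\zeta'$, counted with multiplicity, and
$\val P_f(\zeta)=\sum_{\zeta'}\val(\zeta-\zeta')$ for small $\zeta$. By
\eqref{side}, $n(\Delta)=0$. Thus $A_l({\bf g}(z))$ has no small poles other
than $0,s$, and has exactly $n_l:=n(A_l)$ small zeros other than $0,s$.
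Likewise $n(A'_k)\geq0$.

{\it Step 2: proof of (i) and (ii).}
By Lemma \ref{chamber}(i), $\tau_k(r-p-q)=n(t_k)=\sum_ln_l\tau_k(v_l)$ for all
$k$. Since $r-p-q\in\Z^\ell$, this gives $r-p-q=\sum_ln_lv_l$. The weights of
the cycles add up, so $\sum_{l\notin J}n_lh_{i_l}=0$. Hence $n_l=0$ for
$l\notin J$, which proves (i).

If $n=j{\bf 1}_k$, then $\delta_k(r)=\delta_k(p+q)$. Since
$\nu_p(1+t_k/t_{k^+})=\min(0,\delta_k(p))$, and similarly for $q$ and $r$, the
inequality $n(A'_k)\geq0$ is (ii).

{\it Step 3: clusters of zeros.}
From now on a {\it zero} means one of the small zeros found in Step 1, repeated
according to its multiplicity. Each zero $\zeta$ belongs to exactly one $A_k$,
and we write $k(\zeta)=k\in J$. For small $\zeta$ and $\sigma>0$ define
\[
\Gamma(\zeta,\sigma)=\min(\sigma,\val\zeta)\,p+\min(\sigma,\val(\zeta-s))\,q
+\sum_{\text{zeros }\zeta'}\min(\sigma,\val(\zeta-\zeta'))\,v_{k(\zeta')}.
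\]
This does not change if $\zeta$ is moved by an element of valuation
$\geq\sigma$. If $\zeta$ is a zero and $k=k(\zeta)$, then
$t_k/t_{k^+}=\prod_{l\neq k}A_l^{\delta_k(v_l)}$ takes the value $-1$ at
${\bf g}(\zeta)$, by Lemma \ref{chamber}(iii). Taking valuations and using
\eqref{factor}, we obtain
\begin{equation}\label{leaf}
\delta_{k(\zeta)}(\Gamma(\zeta,\sigma'))=0\qquad(\sigma'\gg0).
\end{equation}

For a zero $\zeta_0$ put $\sigma(\zeta_0)=\max(\val\zeta_0,\val(\zeta_0-s))$. For
$\sigma\geq\sigma(\zeta_0)$, let $C=C(\zeta_0,\sigma)$ be the collection of zeros
$\zeta$ with $\val(\zeta-\zeta_0)>\sigma$, and
$n_C=\sum_{\zeta\in C}{\bf 1}_{k(\zeta)}$. We claim that
\begin{equation}\label{twig}
\Gamma(\zeta_0,\sigma)\in W(n_C).
\end{equation}
For $\zeta\in C$ and $\sigma'\gg0$, the ultrametric inequality gives
\[
\Gamma(\zeta,\sigma')=\Gamma(\zeta_0,\sigma)
+\sum_{\zeta'\in C}\bigl(\min(\sigma',\val(\zeta-\zeta'))-\sigma\bigr)
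v_{k(\zeta')}.
\]
Apply $d_{k(\zeta)}\delta_{k(\zeta)}$ and sum over $\zeta\in C$. The left side
vanishes by \eqref{leaf}, and the double sum vanishes by \eqref{skew}. Hence
$\Gamma(\zeta_0,\sigma)\in n_C^\perp$, which is \eqref{twig} if $n_C$ is simple.

Suppose that $n_C$ is not simple. As $\sigma'\geq\sigma$ grows,
$C'=C(\zeta_0,\sigma')$ shrinks right-continuously until $n_{C'}$ is simple, and
the right derivative of $\Gamma(\zeta_0,\sigma')$ is $v(n_{C'})$. Take the first
$\sigma'$ for which $n_{C'}$ is not proportional to $n_C$. Then
$\Gamma(\zeta_0,\sigma')$ lies in $\Gamma(\zeta_0,\sigma)+\R_{\geq0}v(n_C)$, and
it lies in $n_{C'}^\perp$ by what we have just shown. By \eqref{W}, this proves
\eqref{twig}.

{\it Step 4: proof of (iii).}
We may assume $n\ne0$. The clusters $C=C(\zeta,\sigma(\zeta))$ partition the
zeros, and $\sigma(\zeta)$ has a constant value $\sigma_C$ on each of them. Let
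$\sigma_0=\sigma(\zeta_0)$ be the least of these values. If $\sigma_0\leq1$, then
$s$ and all zeros have valuation $\geq\sigma_0$. So
$\Gamma(\zeta_0,\sigma_0)=\sigma_0r$, and \eqref{twig} contradicts the regularity
of $r$.

Hence each cluster satisfies either $\val\zeta=\sigma_C>1$ and
$\val(\zeta-s)=1$, or the same with $0$ and $s$ exchanged. Summing over the
clusters of the first kind, we have
\[
\Gamma(0,1+\sigma)=r+\sigma p+\sum_C\min(\sigma,\sigma_C-1)\,v(n_C).
\]
For $\zeta$ in such a cluster,
$\Gamma(0,\sigma_C)=\Gamma(\zeta,\sigma_C)\in W(n_C)$. So this is a path from $r$
in the direction $p$. In the same way $\Gamma(s,1+\sigma)$ is a path from $r$ in
the direction $q$, which uses the remaining clusters. \qed

\section{Translation of the MV basis}

We identify $\cR_m$ with its image under $\sF$, and put
$S_p=\sF(\lan Z_p\ran)$ for a label $p$.

\subsection{Pointedness}

\begin{lem}\label{lex}
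The lexicographically largest term of $S_p$ is $\xi^p$, with coefficient $1$.
For labels $p,q$, the sum $p+q$ is a label, and $S_{p+q}$ has coefficient $1$ in
$S_pS_q$.
\end{lem}
\Proof
Let $Z_p=Z_1\ltimes\cdots\ltimes Z_m$ and
$S'_p=\sF(\lan Z_1\ran\ot\cdots\ot\lan Z_m\ran)=\xi^\blm\prod_af_{Z_a}(\sn_a)$.
By Theorem \ref{BKK}(i), the largest term of $f_{Z_a}(\sn_a)$ involves only the
$a$-th block and is given by the string of $Z_a$. So the largest term of $S'_p$
is $\xi^p$.

Now $S'_p$ is a product of $m$ MV basis vectors, each with at most one
nontrivial factor, whose labels add up to $p$. By Proposition \ref{trop}(i) and
Theorem \ref{BGL}(iv), $S'_p-S_p$ is a combination of $S_{p+v(n)}$ with
$n\ne0$. Such $v(n)$ are lexicographically negative, so the first claim follows
by induction on the finitely many labels of type $\blm$. The second follows from
the first and Proposition \ref{trop}(i). \qed

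Fix a block $a$, and number its letters $j_1,\dots,j_N$. Put
$w_{(l)}=s_{j_1}\cdots s_{j_l}$ and $\al^{(l)}=w_{(l-1)}\al_{j_l}$. Let
$0\leq l_0\leq N$ and $\lm,\kappa\in P_+$ be such that
$\omega=w_{(l_0)}^{-1}(\lm-\kappa)$ is dominant. Define
$p(a,l_0,\lm,\kappa)\in M$ as follows. Its $a$-th weight is $\lm$, and its
$(a+1)$-st weight is $\kappa^*$ if $a<m$. Its $l$-th coordinate in the block $a$
is $\lan\al^{(l)},\lm\ran$ for $l\leq l_0$, and $\lan\al^{(l)},\kappa\ran$ for
$l>l_0$. All other entries are $0$.

\begin{lem}\label{mono}
Each $p=p(a,l_0,\lm,\kappa)$ is a label, $S_p=\xi^p$, and $\delta_k(p)\geq0$ for
all $k\in J$. These elements generate the group $M$.
\end{lem}
\Proof
By \cite{PRV}, $V(\omega)$ occurs in $V(\lm)\ot V(\kappa^*)$. Its highest weight
vectors are the $U^\vee$-equivariant maps $\phi:V(\kappa)\to V(\lm)$ of weight
$\omega$. Let $u$ be a lowest weight vector of $V(\kappa)$. Then
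$\phi\mapsto\phi(u)$ identifies these maps with the vectors in
$V(\lm)_{\omega+w_0\kappa}$ killed by all $E_i^{1+\lan\al_i,\kappa^*\ran}$. By
Theorem \ref{BGL}(iii), there is therefore an MV basis vector of the form $\phi$,
placed in the factors $a,a+1$, if $a<m$, and of the form $\phi(u)$, placed in
the last factor, if $a=m$.

In both cases its image under $\sF$ is proportional to
$\xi^\blm(u^*_\lm\sn')(\phi(\sn''u))$, where $\sn'$ and $\sn''$ are the products
of the first $l_0$ and of the last $N-l_0$ exponentials of the block $a$. Now
$u_\lm^*\sn'$ and $\sn''u$ lie in Demazure modules. The former is supported on
weights $\geq w_{(l_0)}^{-1}\lm$, and the latter on weights
$\leq w_{(l_0)}^{-1}\kappa$. These two bounds differ by $\omega$, so only the
extremal components contribute. They are obtained by taking the highest power of
each $E_{j_l}$ in turn, and are proportional to
$\prod_{l\leq l_0}\xi_l^{\lan\al^{(l)},\lm\ran}$ and
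$\prod_{l>l_0}\xi_l^{\lan\al^{(l)},\kappa\ran}$, with the variables numbered
within the block. So the image is a multiple of $\xi^p$, and by Lemma \ref{lex}
it is $S_p=\xi^p$.

Subtracting from $\lm$ the first $l$ terms $p_kh_{i_k}$ of the block gives
$w_{(l)}^{-1}\lm$ for $l\leq l_0$, and $\omega+w_{(l)}^{-1}\kappa$ for
$l\geq l_0$. Hence
\begin{equation}\label{taup}
\tau_k(p)=\begin{cases}0&k\leq(a-1)N+l_0,\\
-\lan\al_{i_k},\omega\ran&k>(a-1)N+l_0,\end{cases}
\end{equation}
and $\delta_k(p)\geq0$.

The elements $p(a,0,\lm,0)$ generate $P^m$. For $l_0\geq1$, take for $\omega$ the
$j_{l_0}$-th fundamental weight of $G^\vee$, and take $\kappa$ large. Modulo
$P^m$, the difference $p(a,l_0,\lm,\kappa)-p(a,0,\kappa,\kappa)$ is supported on
the first $l_0$ positions of the block $a$, with last entry $-1$. These vectors
generate $\Z^\ell$. \qed

Let $M_0$ be the monoid generated by the elements of Lemma \ref{mono}. Any
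finite subset of $M$ can be moved into $M_0$ by adding an element of $M_0$.

\begin{lem}\label{pointed}
For any label $p$, the function $\xi^{-p}S_p$ is a polynomial in the $Y_k$ with
constant term $1$.
\end{lem}
\Proof
Let $\prec$ be a total group order on $M$ with $v_k\prec0$ for $k\in J$. For
$0\ne f\in\cR_m$, let ${\rm top}(f)$ be the largest label in the expansion of $f$
in the MV basis. By Proposition \ref{trop}(i) and Lemma \ref{lex},
${\rm top}(ff')={\rm top}(f)+{\rm top}(f')$. By Lemma \ref{mono}, for $q\in M_0$
we have $\xi^q\in\cR_m$ and ${\rm top}(\xi^q)=q$.

Choose $q\in M_0$ such that all exponents of $\xi^qS_p$ lie in $M_0$. The largest
of them is ${\rm top}(\xi^qS_p)=q+p$. So $p$ is the largest exponent of $S_p$ for
every such order. By separation, all exponents lie in
$p+\sum_{k\in J}\R_{\geq0}v_k$. As the $v_k$ are part of a basis of $M$, they lie
in $p+v(\N^J)$. The constant term is given by Lemma \ref{lex}. \qed

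\subsection{The monoid $\mathcal H$}
For $\kappa\in P_+$ set $H_0(\kappa)=p(1,0,\kappa^*,0)$ and
$H_a(\kappa)=p(a,0,\kappa,\kappa)$ $(1\leq a\leq m)$. Let $\mathcal H$ be the
monoid they generate. By \eqref{taup}, all $\delta_k$ vanish on $\mathcal H$. It
plays the role of the translation lattice of \cite[Sect.8]{KN}.

\begin{pro}\label{translate}
\begin{enumerate}
\item For any $p\in M$ there is $H\in\mathcal H$ such that $p+H$ is a label.
\item If $p$ is a label and $H\in\mathcal H$, then $S_{p+H}=\xi^HS_p$.
\end{enumerate}
\end{pro}
\Proof
(i) We have
$z^\kappa{\bf y}_i(cz^{\lan\al_i,\kappa\ran})={\bf y}_i(c)z^{s_i\kappa}$. So
multiplication by $z^{H_a(\kappa)}$ in $\mathbb T(\cK)$ replaces $b_a$ by
$b_az^{-\kappa^*}$ and $b_{a+1}$ by $z^{\kappa^*}b_{a+1}$, where $b_0$ and
$b_{m+1}$ are to be ignored. By \eqref{half}, it adds $\lan\al_i,\kappa^*\ran$ to
$\widetilde\Phi^{(+)}_i$ on the block $a$ and to $\widetilde\Phi^{(-)}_i$ on the
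block $a+1$, and leaves the other half potentials unchanged. Take
$H=\sum_aH_a(\kappa)$ with $\kappa$ large, and apply Theorem \ref{string}(ii).

(ii) We may assume $H=H_a(\kappa)$. By Proposition \ref{fusion} and Lemmas
\ref{lex} and \ref{mono}, it suffices to show that the special fibre of
$\mathcal Y(Z_p,Z_H)$ is irreducible. If $a=0$, then $Z_H$ is a point, and the
fibre over any $s$ is $(z-s)^{\kappa^*}\overline{Z_p}$.

Let $a\geq1$. Consider the tuples in which $L_a$ is in position at most $\kappa$
relative to $L_0$, and $L_b=L_0$ for $b\ne a$. They form an irreducible variety
of dimension $\lan2\rho,\kappa\ran$, whose general point has
$L_a\in T_{w_0\kappa}$. By Theorem \ref{BGL}(i),(ii), it is $\overline{Z_H}$.

Now consider the triples $(s,L,L'_a)$ with $s\in\C$, $L\in\overline{Z_p}$, and
$L'_a$ a modification of $L_a$ at $s$ bounded by $\kappa$. They form an
irreducible variety, projective over $\C$ with irreducible fibres. Replacing
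$L_a$ by $L'_a$ maps it onto $\mathcal Y(Z_p,Z_H)$, since the image is closed and
irreducible, and is correct over $s\ne0$. Hence the special fibre is
irreducible. \qed

For arbitrary $p\in M$ define $S_p=\xi^{-H}S_{p+H}$, with $H$ as in (i). By (ii)
this is independent of $H$, and by Lemma \ref{pointed} it is a pointed family.
The $\delta_k$ and the cones \eqref{W} are invariant under translation by
$\R\mathcal H$. So Proposition \ref{trop} remains true for all $p,q,r\in M$, and
we have:

\begin{cor}\label{ST}
The family $(S_p)_{p\in M}$ satisfies the condition ${\bf T}$.
\end{cor}

\subsection{Simple classes}

\begin{lem}\label{rank1}
The family $(S_p)_{p\in M}$ satisfies the formula \eqref{theta1}.
\end{lem}
\Proof
Fix $k\in J$, put $i=i_k$, and let $F_p\in\C[Y_k]$ be obtained from
$\xi^{-p}S_p$ by setting the other $Y_j$ to $0$. By Proposition \ref{trop}(ii),
$F_pF_q=F_{p+q}$ if $\delta_k(p)\delta_k(q)\geq0$. By Lemma \ref{mono} we get
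$F_p=1$, first for $p\in M_0$ and then whenever $\delta_k(p)\geq0$. It remains to
show that $F_p=1+Y_k$ if $\delta_k(p)=-1$. Proposition \ref{trop}(ii) with $q=-p$
shows that $F_p=F_pF_{-p}$ has degree at most one. So it suffices to prove
$F_p(-1)=0$, and we may assume that $p$ is a label.

Substitute
\[
\xi_k\mapsto\xi'/\epsilon,\qquad\xi_{k^+}\mapsto\xi''-\xi'/\epsilon,\qquad
\xi_l\mapsto\epsilon^{-\ba_{i_l,i}}\xi_l\quad(k<l<k^+).
\]
By the Serre relations, the conjugate of $\epsilon^{-\ba_{i_l,i}}E_{i_l}$ by
$\exp(\xi'E_i/\epsilon)$ is regular at $\epsilon=0$. Hence every $\sn_a$ is
regular there, except when $a=a(k^+)>a(k)$. In that case
$\exp(\xi'E_i/\epsilon)\sn_a$ is regular, so $u^*_{\lm_a}\sn_a$ has a pole of
order at most $o_k$. Thus $\epsilon^{o_k}S_p$ is regular at $\epsilon=0$.

Group the terms of $S_p$ by cosets of $\Z v_k$, as $\sum_q\xi^qG_q(Y_k)$, and let
$e$ be the order of $G_q$ at $-1$. Since $1+Y_k\mapsto\epsilon\xi''/\xi'$, it
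follows from \eqref{delta} that $\epsilon^{o_k}\xi^qG_q$ has order
$\delta_k(q)+e$ in $\epsilon$. Its leading coefficient is proportional to
\[
\xi'^{\,q_k+q_{k^+}-e}\,\xi''^{\,e}\prod_{l\ne k,k^+}\xi_l^{q_l}.
\]
This monomial determines the coset, so no cancellation occurs, and
$\delta_k(q)+e\geq0$ for each coset. The coset of $p$ gives $F_p(-1)=0$. \qed

\section{Coincidence of the Satake basis and the theta basis}

\subsection{Tensor products}

\begin{thm}\label{main}
Let $G^\vee$ be any simply connected simple algebraic group and $m\geq1$. Then
$\sF(\lan Z_p\ran)=\vartheta_p$ for every label $p$. The MV basis of $\cR_m$ is
exactly the set of theta functions contained in $\cR_m$.
\end{thm}
\Proof
By Lemma \ref{mono} and Theorem \ref{GHKK}(ii), $S_p=\xi^p=\vartheta_p$ on a
generating set of $M$. By Corollary \ref{ST} and Lemma \ref{rank1}, Theorem
\ref{unique} applies, and $S_p=\vartheta_p$ for all $p\in M$. The second claim
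holds because the MV basis spans $\cR_m$ and the theta functions are linearly
independent. \qed

\begin{ex}
Let $G^\vee=SL_2$ and $m=2$, and let $u_+,u_-$ be the MV basis of $\C^2$. On
$\C^2\ot\C^2$ we have $\sF(u_-\ot u_+)=\xi^\blm(\xi_1+\xi_2)$ and
$\sF(u_+\ot u_-)=\xi^\blm\xi_2$. Here $\delta_1=1-p_1-p_2$, so the theta
functions of weight zero are $\xi^\blm\xi_1$ and $\xi^\blm\xi_2$. They
correspond to the MV basis vectors $u_-\ot u_+-u_+\ot u_-$ and $u_+\ot u_-$.
\end{ex}

\subsection{Tensor invariants}
Let $m\geq1$, and let
\[
\mathcal S_{m+2}=\bigoplus V(\lm_0,\lm_1,\dots,\lm_{m+1})^{G^\vee}
\]
be the coordinate ring of the configuration space of $m+2$ decorated flags. For
an invariant $v$, let $\res v\in V(\lm_1,\dots,\lm_m)$ be its coefficient at the
lowest MV basis vector of $V(\lm_0)$ and at $u_{\lm_{m+1}}$. This amounts to
putting the first and the last flag in standard opposite position. So $\res$ is
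multiplicative, and it is injective on each summand. The weight of $\res v$ is
$\lm_0^*-\lm_{m+1}$. Hence
\[
\widehat\sF:\mathcal S_{m+2}\to\C[P\oplus M],\qquad
\widehat\sF(v)=\xi^{\lm_0}\,\sF(\res v)
\]
is an injective algebra homomorphism.

We extend the $\delta_k$ by zero on the new summand $P$, so that the theta
functions are the $\xi^{\lm_0}\vartheta_p$. This is the standard cluster chart of
the configuration space (\cite{FG,GS2}, see also \cite{SW}) for the triangulation
of the $(m+2)$-gon by the diagonals through the vertex $0$, the blocks of
${\bf i}$ being the words of the triangles. The signs of the decorations are fixed
so that this chart is positive.

\begin{thm}\label{satake}
Under $\widehat\sF$, the Satake basis of $\mathcal S_{m+2}$ is exactly the set of
theta functions contained in $\mathcal S_{m+2}$.
\end{thm}
\Proof
As above, it suffices to show that $\sF(\res v)$ is a theta function for each
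Satake basis vector $v$. Add blocks numbered $0$ and $m+1$ to the word ${\bf i}$,
and let $\sF'$ be the map \eqref{F} for $m+2$ factors. By Theorem \ref{BGL}(iii)
and Theorem \ref{main}, $\sF'(v)=\vartheta_{p'}$ for some label $p'$.

Since $v$ is invariant, $\sF'(v)$ does not depend on the variables of the last
block, so we may set them to $0$. Consider the part of $\sF'(v)$ of highest total
degree in the variables of the block $0$. It comes from the lowest weight of
$V(\lm_0)$, and equals a monomial in these variables times $\sF(\res v)$, apart
from the factors recording $\lm_0$ and $\lm_{m+1}$. No $Y_k$ raises this degree,
so this part contains $\xi^{p'}$. It therefore consists of the terms
$\xi^{p'}Y^n$ of $\vartheta_{p'}$ for which $v(n)$ vanishes on the blocks $0$ and
$m+1$. As $v_k=e_{k^+}-e_k$, this means that $n$ is supported on those $k$ for
which both $k$ and $k^+$ lie in the blocks $1,\dots,m$, that is, on $J$.

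Let $p\in M$ be the middle part of $p'$. We have shown that
$\xi^{-p}\sF(\res v)$ is obtained from $\xi^{-p'}\vartheta_{p'}$ by setting
$Y_k=0$ for $k\notin J$. By \eqref{delta}, the $\delta_k$ with $k\in J$ factor
through the projection to $M$. By the remark after Theorem \ref{GHKK}, we conclude
that $\sF(\res v)=\vartheta_p$. \qed

\begin{cor}
The MV basis of $\cR_m$ and the Satake basis of $\mathcal S_{m+2}$ have the
following properties.
\begin{enumerate}
\item Every cluster monomial which lies in the ring is a basis vector.
\item Every basis vector is a Laurent polynomial with non-negative integer
coefficients in every cluster. In particular, it is positive on positive
configurations of decorated flags.
\item The multiplicities in the fusion $Z*Z'$ are the structure constants of
theta functions. The multiplicities in Theorem \ref{BGL}(iv) are the coefficients
in the theta basis of a product of $m$ theta functions. Thus both are computed by
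counting broken lines.
\end{enumerate}
\end{cor}
\Proof
(i) and (ii) follow from Theorems \ref{main}, \ref{satake} and \ref{GHKK}(iii).
For (iii), use Proposition \ref{fusion} and the factorization of $S'_p$ in the
proof of Lemma \ref{lex}. \qed

\end{document}
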